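# The complexity of properly learning decision trees with queries

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the time needed to properly learn size-$s$ decision trees with membership queries, up to $\mathrm{poly}(\log\log s)$ factors in the exponent, assuming the randomized Exponential Time Hypothesis.

In the distribution-free model the answer is $s^{\tilde\Theta(\log s)}$, for every constant error below $1/2$. The Ehrenfeucht–Haussler algorithm is therefore nearly optimal even among query learners, as Koch, Strassle and Tan conjectured. Under the uniform distribution, with error $\varepsilon\ge 1/s$, the exponent is $\sqrt{\log(1/\varepsilon)}$, and both the upper and the lower bound are new. In particular there is no $\mathrm{poly}(N,s,1/\varepsilon)$-time proper learner on $N$ variables, which answers an open problem of Blanc, Lange, Qiao and Tan. The lower bounds place no restriction on the size of the output tree.

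## 1. Introduction

The *size* of a decision tree is its number of leaves. A *proper learner* receives membership queries to a function $f:\{0,1\}^N\to\{0,1\}$ computed by a size-$s$ tree, and labeled examples from a distribution $\mathcal D$. With probability at least $2/3$, it must output a decision tree with error at most $\varepsilon$ under $\mathcal D$. The output may be as large as the running time allows.

The randomized Exponential Time Hypothesis (rETH) says that, for some $\delta>0$, no bounded-error algorithm decides $n$-variable 3SAT in time $O(2^{\delta n})$. Logarithms are base 2.

### 1.1 Previous results

**Distribution-free learning.** Ehrenfeucht and Haussler [EH] gave a proper learner with running time $\mathrm{poly}(N^{\log s},1/\varepsilon)$. It uses no queries.

For query learners, Koch, Strassle and Tan proved NP-hardness when the output must have size $s$ [KST2], and then size $Cs$ for any constant $C$ [KST3]. Under a quasipolynomial hardness assumption they reached $s\cdot 2^{(\log s)^{\alpha}}$ for any $\alpha<1$. They conjectured that the algorithm of [EH] is optimal even for query learners. However, a polynomial-time query learner that outputs trees of size $s^2$ had not been ruled out.

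Stronger lower bounds were known without queries: $N^{\tilde\Omega(\log\log N)}$ under rETH [KST1], and $N^{\tilde\Omega(\log N)}$ under a conjecture on parameterized set cover [KST1] or exponential hardness of LWE [Var]. The last bound holds even for improper learners. With queries, improper learning takes polynomial time [Bsh].

**The uniform distribution.** The fastest known proper learner is due to Blanc, Lange, Qiao and Tan [BLQT1]. It runs in time $\mathrm{poly}(N)\cdot(s/\varepsilon)^{O(\log(1/\varepsilon)+\log\log s)}$. They asked for a $\mathrm{poly}(N,s,1/\varepsilon)$-time algorithm, and noted that this is open even if the output may have any size [BLQT2, Open Problem 1]. No superpolynomial lower bound was known.

**Minimization.** Given a tree of size $S$, let $\mathrm{OPT}$ be the size of the smallest equivalent tree. Sieling [Sie] showed that approximating it within any constant factor is NP-hard. He also ruled out the factor $2^{(\log \mathrm{OPT})^\alpha}$, $\alpha<1$, under a quasipolynomial hardness assumption.

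### 1.2 New results

Throughout, $c$ is a sufficiently large absolute constant.

**Theorem 1 (distribution-free lower bound).** Assume rETH and fix $\varepsilon<1/2$. No distribution-free membership-query algorithm properly learns size-$s$ trees on $N=s$ variables to error $\varepsilon$ in time
$$s^{\log s/(\log\log s)^{c}}.$$

**Theorem 2 (uniform-distribution lower bound).** Assume rETH. Let $E:\mathbb N\to\mathbb N$ be computable in time $\mathrm{poly}(d)$, with $(\log d)^{2c}\le E(d)\le d$ and $E(d+1)\le 2E(d)$ for all large $d$. Put $s=2^d$ and $\varepsilon=2^{-E(d)}$. No membership-query algorithm properly learns depth-$d$ trees on $N=s$ variables to error $\varepsilon$ under the uniform distribution in time
$$s^{\sqrt{\log(1/\varepsilon)}/(\log\log s)^{c}}.$$

Depth-$d$ trees have size at most $s$. So under rETH the algorithm requested in [BLQT2] does not exist. Superpolynomial time is already needed at error $2^{-(\log\log s)^{2c+2}}$.

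**Theorem 3 (matching algorithm).** For all $s\ge4$ and $0<\varepsilon<1/2$, size-$s$ trees can be properly learned with membership queries under the uniform distribution in time
$$\mathrm{poly}(N)\cdot(s/\varepsilon)^{O\left(\sqrt{\log(1/\varepsilon)}+\log\log s\right)}.$$

At $\varepsilon=1/s$ this improves the previous $s^{O(\log s)}$ to $s^{O(\sqrt{\log s})}$. Unlike the algorithm of [BLQT1], ours may output a tree larger than $s$, and we analyze only the realizable case.

**Corollary 4 (minimization).** Assume rETH, and fix $K\ge1$ and $0<\delta\le1$. No randomized polynomial-time algorithm, given a tree of size $S$, outputs an equivalent tree of size at most $\mathrm{OPT}^K\cdot S^{1-\delta}$.

In particular, the trivial approximation ratio $S$ cannot be improved to $S^{1-\delta}$.

Both learning problems have quasipolynomial-time algorithms. Replacing the lower bounds by NP-hardness would therefore put NP in randomized quasipolynomial time.

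### 1.3 Ideas and credit

Split the variables of a 3-CNF into blocks, and give the target function one input cell for each block and each assignment to that block. A tree can then encode a satisfying assignment in its choice of which few cells to read. Tables of this kind appear in work on automating tree-like resolution [dR] and on learning from random examples [CRGS, Var].

The difficulty with queries is that the reduction must evaluate the target on *every* input without knowing a satisfying assignment. The small tree must also be correct on every input. Our targets therefore have the form "there exists a witness", with few enough potential witnesses that the reduction can try them all. A satisfying assignment lets a tree locate the only possible witness. Without one, a small tree cannot locate it.

For Theorem 2 the witnesses must also be short. We combine the Merkle-tree arguments of Kilian and Micali [Mer, Kil, Mic] with a variant of the pointer functions of [GPW, ABB+].

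Theorem 3 uses a multiplicative version of the pruning lemma of [BLQT1]. We prove it by the hybrid argument of [OSSS] and then iterate it.

## 2. Preliminaries

We assume that no tree queries a variable twice on a path. We freely pad functions with irrelevant, independent, uniform variables. These do not help a tree, since they can be fixed to their best values.

**Gap instances.** Fix constants $B$ and $\gamma\in(0,1)$. A 3-CNF with $n$ variables and $m$ nonempty clauses is *admissible* if $m$ is a power of two and every variable occurs in between $1$ and $B$ clauses. Then $n/3\le m\le Bn$. The formula is *far* if every assignment falsifies at least $\gamma m$ clauses.

**Fact 5.** There are constants $B$, $\gamma$ and $c_0\ge1$ for which the following holds. Under rETH, no randomized algorithm distinguishes satisfiable from far admissible formulas in time $2^{O(n/(\log n)^{c_0})}$.

*Proof.* By sparsification [IPZ], rETH excludes time $2^{o(M)}$ for 3SAT with $M$ clauses. The quasilinear PCP theorem [Din, BS] reduces such a formula in polynomial time to a constant-gap instance of size $M(\log M)^{O(1)}$, with perfect completeness. Bounding occurrences [PY] costs constant factors in size and gap. So does repeating some clauses once to make $m$ a power of two. For large enough $c_0$ we get $n/(\log n)^{c_0}=o(M)$. ∎

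This is the only nonelementary result we use. From now on $\varphi$ is admissible, $n$ is sufficiently large, and
$$\ell=\lceil\log n\rceil,\qquad L=\lceil10\ell/\gamma\rceil,\qquad w=L\log m=\Theta(\ell^2).$$

**Tests.** A *test* $C$ is a sequence of $L$ clauses of $\varphi$. We identify the set of tests with $\{0,1\}^w$. An assignment *passes* $C$ if it satisfies all $L$ clauses. If $\varphi$ is far, then for every assignment $\tau$,
$$\Pr_C[\tau\text{ passes }C]\le(1-\gamma)^L\le n^{-10}.\tag{1}$$

**Blocks.** Given a block length $b$, let $k$ be the least power of two with $k\ge n/b$. Add dummy variables and split the variables into $k$ blocks of length $b$. We write assignments as $\tau=(\tau_1,\dots,\tau_k)$ with $\tau_j\in\{0,1\}^b$. Let $J(C)$ be the set of blocks containing a variable of $C$, so $1\le|J(C)|\le3L$.

**Cells and transcripts.** The input bits of our target functions are grouped into *cells*. A deterministic procedure that adaptively reads whole cells produces a *transcript*, which is the partial assignment it has seen. Its transcripts partition the input space. On a uniform input, conditioned on the transcript, the unread cells are independent and uniform.

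Let $T$ be a tree of size at most $2^n$. Its *truncated run* follows $T$ for at most $2n$ steps, reading a whole cell whenever $T$ asks for one of its bits. It reads at most $2n$ cells. On a uniform input it fails to reach a leaf with probability at most $2^n\cdot2^{-2n}=2^{-n}$.

## 3. The distribution-free lower bound

**Proposition 6.** In time $2^{O(\sqrt n\,\ell^4)}$ one can construct from $\varphi$ a DNF $f$ and a sampler for a distribution $\mathcal D$, with sampling time obeying the same bound, such that:

1. If $\varphi$ is satisfiable, then $f$ has a decision tree of size $2^{O(\sqrt n\,\ell^4)}$. So does the OR of any subset of its terms.
2. If $\varphi$ is far, then every tree of size at most $2^n$ has error at least $1/2-O(1/\ell)$ with respect to $f$ under $\mathcal D$.

### 3.1 Construction

Let $b=\lceil\sqrt n\rceil$, $t=b\ell^2$ and $\mathbb F=\mathrm{GF}(2^w)$. Let
$$\Omega=[k]\times\{0,1\}^{4\ell}\times\{0,1\}^{3L}.$$
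Since $|\Omega|=n^{O(1)}$ and $|\mathbb F|=2^{\Theta(\ell^2)}$, we may regard $\Omega$ as a subset of $\mathbb F$.

A *seed* $A=(C,H,R)$ consists of a test $C$, a matrix $H\in\mathbb F_2^{4\ell\times b}$, and a polynomial $R$ over $\mathbb F$ of degree at most $t$. We identify the set of seeds with $\{0,1\}^\lambda$, where
$$\lambda=w+4\ell b+(t+1)w=O(\sqrt n\,\ell^4).$$

For an assignment $a\in\{0,1\}^b$ to block $j$, define its *digest*
$$e_A(j,a)=(j,\;Ha,\;a|_C)\in\Omega.$$
Here $a|_C$ lists the values that $a$ gives to the variables of $C$ in block $j$, padded with zeros to length $3L$. The digest does not depend on $R$. Put
$$Z_A=\{z\in\mathbb F^k:\text{ some $\tau$ passing $C$ has }z_j=R(e_A(j,\tau_j))\text{ for all }j\in J(C)\}.$$

The input has two kinds of cells:

- $x[j,a]\in\mathbb F$, for $j\in[k]$ and $a\in\{0,1\}^b$;
- $y[z]\in\{0,1\}^\lambda$, for $z\in\mathbb F^k$.

The total number of bits is $N=2^{O(\sqrt n\,\ell^2)}$. For each seed $A$, the term $\Gamma_A$ requires
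$$x[j,a]=R(e_A(j,a))\quad\text{for all } j\in J(C),\ a\in\{0,1\}^b,$$
$$y[z]=A\quad\text{for all }z\in Z_A.$$
Define $f=\bigvee_A\Gamma_A$. To compute $Z_A$ it suffices to enumerate the at most $2^{3Lb}$ assignments to the blocks in $J(C)$. So $f$ can be written down in the stated time.

Let $\mathcal U$ be the uniform distribution. The *planted* distribution $\mathcal P$ picks a uniform seed $A$, sets the cells mentioned by $\Gamma_A$ as that term requires, and fills all other cells uniformly. Let $\mathcal D=\frac12(\mathcal U+\mathcal P)$.

### 3.2 Satisfiable formulas

Let $\sigma$ satisfy $\varphi$. The tree does the following.

1. Read $z=(x[1,\sigma_1],\dots,x[k,\sigma_k])$.
2. Read the seed $A=y[z]$.
3. Test the literals of $\Gamma_A$ one at a time. Reject at the first false literal, and accept if there is none.

Its size is at most $2^{kw+\lambda}(N+1)$. If it accepts, then $f=1$.

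Conversely, suppose the input satisfies $\Gamma_{A'}$. The assignment $\sigma$ passes every test, so the conditions on $x$ give $z\in Z_{A'}$. Hence $y[z]=A'$, and the tree accepts.

For the OR of a subset of the terms, the tree also rejects if $\Gamma_A$ is outside the subset. This proves part 1.

### 3.3 Far formulas

Call a partial assignment to cells *regular* if the values it gives to $x$-cells are pairwise distinct. Write $\mathcal P(\pi)$ and $\mathcal U(\pi)$ for the probabilities of agreeing with $\pi$.

**Lemma 7.** If $\varphi$ is far and $\pi$ is a regular assignment to at most $2n$ cells, then $\mathcal P(\pi)\ge(1-O(1/\ell))\,\mathcal U(\pi)$.

*Proof.* Let $X$ be the set of pairs $(j,a)$ such that $\pi$ assigns $x[j,a]$, and write $\pi(j,a)$ for the value. Let $Y$ be the set of $z$ such that $\pi$ assigns $y[z]$.

For $z\in Y$, define an assignment $\tau^z$ as follows. If some $(j,a)\in X$ has $\pi(j,a)=z_j$, put $\tau^z_j=a$. This $a$ is unique by regularity. Otherwise put $\tau^z_j=0^b$. These assignments depend only on $\pi$.

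Consider three bad events for uniform $C$ and $H$.

(a) *More than $t$ pairs $(j,a)\in X$ have $j\in J(C)$.* A block meets at most $Bb$ clauses, so $\Pr[j\in J(C)]\le LBb/m$. The expected number of such pairs is at most $2nLBb/m=O(b\ell)$. By Markov's inequality, this event has probability $O(1/\ell)$.

(b) *$Ha=Ha'$ for two distinct pairs $(j,a),(j,a')\in X$.* This has probability at most $4n^2\cdot2^{-4\ell}$.

(c) *Some $\tau^z$ with $z\in Y$ passes $C$.* By (1), this has probability at most $2n^{-9}$.

Fix $C$ and $H$ avoiding all three events. Let $X'=\{(j,a)\in X:j\in J(C)\}$ and $u=|X'|\le t$. The digests of the pairs in $X'$ are distinct, and the values of a uniform $R$ are $(t+1)$-wise independent. So the event
$$M:\quad R(e_A(j,a))=\pi(j,a)\ \text{ for all }(j,a)\in X'$$
has probability exactly $|\mathbb F|^{-u}$.

Conditioned on $M$, the value of $R$ at any other point of $\Omega$ is uniform. Hence, except with conditional probability $2n|\Omega|/|\mathbb F|\le1/n$, the following holds:

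$(*)$ If $\omega\in\Omega$ has first coordinate $j$ and $R(\omega)=z_j$ for some $z\in Y$, then $\omega$ is the digest of a pair in $X'$.

We claim that $M$ and $(*)$ imply $Y\cap Z_A=\emptyset$. Suppose $z\in Y\cap Z_A$, and let $\tau$ witness $z\in Z_A$. For each $j\in J(C)$, property $(*)$ gives a pair $(j,a)\in X'$ with $e_A(j,\tau_j)=e_A(j,a)$. By $M$ we have $\pi(j,a)=z_j$, so $\tau^z_j=a$. Equality of the digests also gives $a|_C=\tau_j|_C$. Thus $\tau^z$ agrees with $\tau$ on every variable of $C$, and so it passes $C$. This contradicts the exclusion of (c).

Therefore, for such a seed, $\Gamma_A$ fixes only the $u$ cells of $\pi$ indexed by $X'$, and it fixes them as $\pi$ does. The other cells agree with $\pi$ with probability $|\mathbb F|^u\,\mathcal U(\pi)$. So, conditioned on our choice of $C$ and $H$, the planted input agrees with $\pi$ with probability at least
$$|\mathbb F|^{-u}\,(1-1/n)\,|\mathbb F|^{u}\,\mathcal U(\pi).$$
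Averaging over $C$ and $H$ proves the lemma. ∎

Now let $T$ have size at most $2^n$. Under $\mathcal U$, its truncated run reaches a leaf with a regular transcript, except with probability at most $2^{-n}+4n^2/|\mathbb F|$. Summing Lemma 7 over the regular transcripts that end in a 0-leaf gives
$$\mathcal P(T=0)\ge\mathcal U(T=0)-O(1/\ell).$$

Under $\mathcal P$ we always have $f=1$. Each term fixes at least $2^b$ bits, so $\mathcal U(f=1)\le2^{\lambda-2^b}\le 1/n$. The error of $T$ under $\mathcal D$ is therefore at least
$$\tfrac12\big[\mathcal P(T=0)+\mathcal U(T=1)-\mathcal U(f=1)\big]\ge\tfrac12-O(1/\ell).$$
This completes the proof of Proposition 6. ∎

### 3.4 Consequences

Choose $s=2^{\Theta(\sqrt n\,\ell^4)}$ larger than both $N$ and the size bound in Proposition 6(1).

**Proof of Theorem 1.** Suppose the learner exists, and let $c\ge c_0+8$. Pad $f$ to $s$ variables. Run the learner on $f$ and $\mathcal D$ for its allotted time, answering each query and example request in time $\mathrm{poly}(s)$. The total time is
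$$\mathrm{poly}(s)\cdot s^{\log s/(\log\log s)^c}=2^{O(n\ell^{8-c})}\le 2^{O(n/\ell^{c_0})}.$$

Any tree it outputs has size at most $2^n$. Estimate the error of that tree by sampling, and accept if the estimate is below $(\varepsilon+1/2)/2$. Reject if no tree is output. By Proposition 6 this distinguishes satisfiable from far formulas, contradicting Fact 5. ∎

**Proof of Corollary 4.** Suppose the minimizer exists. Equivalence of two trees can be checked in polynomial time by comparing pairs of leaves. By repetition we may thus assume that the minimizer always returns an equivalent tree, and that it meets its size guarantee except with probability $2^{-2\lambda}$.

Put $S^*=(s^K(N+1))^{1/\delta}$. Start from the constant-0 tree and add the terms of $f$ one at a time. To add a term, attach a tree of size at most $N+1$ testing it at every 0-leaf, and run the minimizer. Reject if the result has size greater than $S^*$. Accept if all $2^\lambda$ terms have been added.

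If $\varphi$ is satisfiable, every intermediate function has $\mathrm{OPT}\le s$. With high probability, every result then has size at most
$$s^K\big(S^*(N+1)\big)^{1-\delta}\le S^*,$$
and we accept. If $\varphi$ is far, then $f$ has no tree of size $S^*\le2^n$, and we reject. The running time is $\mathrm{poly}(s)$, contradicting Fact 5. ∎

## 4. The uniform-distribution lower bound

The terms of Section 3 are so wide that the uniform distribution essentially never satisfies them. We now build a function with short witnesses.

**Proposition 8.** Let $1\le b\le n^{1/3}$ be an integer. A randomized algorithm constructs from $\varphi$, in time $2^{O(b\ell^4)}$, a function $f$ on $2^{O(b\ell^4)}$ bits that can be evaluated in time $2^{O(b\ell^4)}$. With probability at least $1-1/n$:

1. If $\varphi$ is satisfiable, then $f$ has a decision tree of depth $O(n\ell^{10}/b)$.
2. If $\varphi$ is far, then every tree of size at most $2^n$ has error at least $2^{-O(b^2\ell^6)}$ under the uniform distribution.

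The construction has two parts. The first is a search problem that is easy when $\varphi$ is satisfiable and hard when $\varphi$ is far. The second is a Boolean function whose witness can be located from any solution to that search problem.

### 4.1 A search problem

Take a complete binary tree whose leaves are the $k$ blocks. Introduce the following $w$-bit cells, called *$x$-cells*:

- $x[j,a]$, for each leaf $j$ and each $a\in\{0,1\}^b$;
- $x[u,\alpha,\beta]$, for each internal node $u$ and all $\alpha,\beta\in\{0,1\}^w$.

An *opening* consists of:

- a test $C$;
- assignments $(a_j)_{j\in J(C)}$ that together pass $C$;
- a value $\mathrm{val}(u)\in\{0,1\}^w$ for each node on a path from a leaf in $J(C)$ to the root, and for each sibling of such a node, with $\mathrm{val}(\mathrm{root})=C$.

The opening is *true* if $x[j,a_j]=\mathrm{val}(j)$ for all $j\in J(C)$, and
$$x[u,\mathrm{val}(u_0),\mathrm{val}(u_1)]=\mathrm{val}(u)$$
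for every internal node $u$ on these paths, where $u_0,u_1$ are its children. We call these $O(\ell^2)$ cells the *cells of the opening*. There are at most $2^\nu$ openings, where
$$\nu=w+3Lb+6Lw(\log k+1)=O(b\ell^4).$$

**Lemma 9.**

1. If $\varphi$ is satisfiable, a true opening can be found on every input by reading $2k-1$ cells.
2. Suppose $\varphi$ is far, and a possibly randomized procedure reads at most $n^2$ of the $x$-cells of a uniform input. The probability that it reads all the cells of some true opening is at most $1/n$.

*Proof.* For part 1, let $\sigma$ satisfy $\varphi$. Read $\mathrm{val}(j)=x[j,\sigma_j]$ at every leaf. Then read $\mathrm{val}(u)=x[u,\mathrm{val}(u_0),\mathrm{val}(u_1)]$ at every internal node, working upward. The root value is a test, and $\sigma$ passes it. Keeping the relevant values gives a true opening.

For part 2, assume no cell is read twice. Before each read at a node $u$ is answered, we associate with it a *decoded assignment* to the blocks below $u$.

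- For $x[j,a]$, it is $a$.
- For $x[u,\alpha,\beta]$, concatenate the decoded assignments of the first earlier read at $u_0$ that returned $\alpha$ and the first earlier read at $u_1$ that returned $\beta$. Use zeros wherever there is no such read.

Call a read *lucky* if its answer has already appeared, either as an earlier answer or as an argument $\alpha,\beta$ of this or an earlier read. Also call a read at the root lucky if its answer is a test passed by its decoded assignment. Each answer is uniform given the past. By (1), the probability of any lucky read is at most
$$n^2\,(3n^2\,2^{-w}+n^{-10})\le1/n.$$

Suppose no read is lucky, but all cells of a true opening are read. Consider a child and its parent on one of the opening's paths, and the opening's cells at these two nodes. The answer at the child is an argument at the parent. So the child's read came first, and no other read returned the same answer. The parent's decoded assignment therefore extends the child's.

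By induction up each path, the decoded assignment at the root equals $a_j$ on every block $j\in J(C)$. It therefore passes $C$. This makes the root read lucky, a contradiction. ∎

### 4.2 The function

Let $\mu=1/(128k)$. Let $t$ be the least power of two with $t\ge b$, and let $h$ be the least power of two with $\mu h\ge2\ell$. The set of *positions* is a grid $\Pi=[t]\times[h]$, with $t$ columns of height $h$. Note that
$$256\,n\ell\le|\Pi|=O(bk\ell)=O(n\ell).$$
Set
$$\theta=\lceil(\nu+1)|\Pi|/k\rceil=O(b^2\ell^5),\qquad\Lambda=\theta\log|\Pi|+\ell=O(b^2\ell^6).$$

For each opening $v$, independently choose a *probe list* $K_v$ of $k$ independent uniform positions. This is the only randomness in the construction. For $S\subseteq\Pi$, let
$$\mathrm{Miss}(S)=\{v:K_v\cap S=\emptyset\}.$$

If $|S|=\theta$, each opening lies in $\mathrm{Miss}(S)$ independently, with probability $(1-\theta/|\Pi|)^k\le2^{-\nu-1}$. So $|\mathrm{Miss}(S)|\ge\Lambda$ with probability at most $2^{\nu\Lambda}2^{-(\nu+1)\Lambda}=2^{-\Lambda}$. A union bound over at most $|\Pi|^\theta$ sets shows that, with probability at least $1-1/n$,
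$$|\mathrm{Miss}(S)|<\Lambda\quad\text{for every $S$ of size }\theta.\tag{2}$$
Assume (2) from now on.

Besides the $x$-cells, the input has three cells for each position $p$.

- A *mark cell* of $\log(1/\mu)$ bits. We say $p$ is *marked* if these bits are all zero.
- A *hint cell*, which holds a position.
- A *record*, which holds two row indices for each column, followed by a list $S_p$ of $\theta$ positions. It has $O(b^2\ell^6)$ bits.

A position $p$ is *valid* if all of the following hold.

- **(V1)** $p$ is marked, and no other position in its column is marked.
- **(V2)** In every other column, the record of $p$ names two distinct marked positions.
- **(V3)** The positions in $S_p$ are distinct, and each of their hint cells holds $p$.
- **(V4)** No opening in $\mathrm{Miss}(S_p)$ is true.

Define $f=1$ if and only if some position is valid. The input length, construction time and evaluation time are all $2^{O(\nu)}$.

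### 4.3 Satisfiable formulas

Given two distinct positions $p$ and $p'$, we can identify one that is not valid by reading $O(\ell)$ bits.

- If they share a column, read the mark cell of $p$. If $p$ is marked, then $p'$ violates (V1). Otherwise $p$ does.
- If they do not, read the two entries of $p$'s record for the column of $p'$, and the mark cells they name. If these are distinct marked positions, then $p'$ violates (V1). Otherwise $p$ violates (V2).

The tree does the following.

1. Find a true opening $v$ using Lemma 9(1).
2. Read the hint cells at the positions in $K_v$. Call their contents the *candidates*.
3. Use the comparison above to eliminate all but one of the distinct candidates.
4. Accept if and only if the remaining candidate is valid.

Suppose $p$ is valid. Since $v$ is true, (V4) gives $K_v\cap S_p\neq\emptyset$. By (V3), $p$ is then a candidate. It is never eliminated, so the tree accepts. Hence the tree computes $f$ on every input.

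Steps 1–3 read $O(k\ell^2)$ bits. In step 4, checking (V1) takes $O(h\ell)=O(k\ell^2)$ bits, and checking (V2) and (V3) takes $O(b^2\ell^6)$ bits. Once (V3) holds, (2) shows that checking (V4) takes $O(\Lambda\ell^2w)=O(b^2\ell^{10})$ bits. Since $b^2\le n/b\le k<2n/b$, the depth is $O(n\ell^{10}/b)$. This proves part 1.

### 4.4 Far formulas

On a uniform input, a given column has at most one mark with probability at most
$$(1+\mu h)(1-\mu)^{h-1}\le2(1+4\ell)e^{-2\ell}\le n^{-2}.$$
So with probability at least $1-1/n$, every column has at least two marks. In particular $\Pr[f=1]\le1/n$.

Let $T$ have size at most $2^n$, and perform its truncated run. The expected number of marks it sees is at most $2n\mu\le t/64$. With probability at least $31/32$, it sees fewer than $t/2$.

In that case, the columns in which no mark has been seen contain more than $|\Pi|/2>2n$ positions. By a fixed rule depending only on the transcript, choose:

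- a position $p$ in such a column whose mark cell and record are both unread;
- a set $S$ of $\theta$ positions whose hint cells are unread, which is possible because $\theta+2n\le|\Pi|$.

Extend the run by reading all mark cells outside the column of $p$, and all cells of all openings in $\mathrm{Miss}(S)$. Call the resulting transcript *good* if:

1. the truncated run reached a leaf and saw fewer than $t/2$ marks;
2. every column other than that of $p$ has at least two marks;
3. no opening in $\mathrm{Miss}(S)$ is true.

The extended run reads at most $2n+O(\Lambda\ell^2)\le n^2$ of the $x$-cells. Lemma 9(2) applies, with the other cells serving as the procedure's randomness. So the transcript is good with probability at least $1-2^{-n}-1/32-2/n\ge0.9$.

Condition on a good transcript. It determines the output of $T$, and the unread cells remain uniform. The position $p$ is valid whenever the following three independent events occur.

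- The position $p$ is marked, and no other position in its column with an unread mark cell is marked. This has probability at least $\mu(1-\mu)^h\ge\mu\,2^{-8\ell}$.
- The record of $p$ equals one fixed string that lists $S$ and names two marks in every other column. This has probability $2^{-O(b^2\ell^6)}$.
- Every hint cell in $S$ holds $p$. This has probability $|\Pi|^{-\theta}$.

Hence $f=1$ with conditional probability at least $\eta=2^{-O(b^2\ell^6)}$.

If the good transcripts on which $T$ outputs 0 have total probability at least $0.4$, then $T$ has error at least $0.4\eta$. Otherwise $T$ outputs 1 with probability at least $1/2$, and its error is at least $1/2-1/n$. This completes the proof of Proposition 8. ∎

### 4.5 Proof of Theorem 2

Let $c\ge c_0+17$, and suppose the learner exists. Given $\varphi$, let $d$ be the least integer with $d\sqrt{E(d)}\ge n\ell^{17}$, and write $E=E(d)$. The assumptions on $E$ give
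$$d\sqrt E=\Theta(n\ell^{17}),\qquad\log d=\Theta(\ell).$$

Set $b=\lfloor\sqrt E/\ell^6\rfloor$. Since $\sqrt E\ge(\log d)^c$, we have $b\ge1$. Since $E^{3/2}\le d\sqrt E=O(n\ell^{17})$, we have $b=O(n^{1/3}\ell^{-1/3})\le n^{1/3}$.

Apply Proposition 8. The number of variables, the construction time and the evaluation time are all at most $2^d$. Pad to exactly $2^d$ variables. With probability at least $1-1/n$:

- If $\varphi$ is satisfiable, then $f$ has a tree of depth $O(n\ell^{16}/\sqrt E)=O(d/\ell)\le d$.
- If $\varphi$ is far, then every tree of size at most $2^n$ has error at least $2^{-O(E/\ell^6)}\ge4\cdot2^{-E}$.

Run the learner for its allotted time, which is
$$2^{d\sqrt E/(\log d)^c}=2^{O(n\ell^{17-c})}\le2^{O(n/\ell^{c_0})}.$$
Reject if it outputs no tree. Otherwise its tree has size at most $2^n$. Use $O(2^E)$ samples to decide whether the error is at most $2^{-E}$ or at least $4\cdot2^{-E}$.

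The allotted time is at least $2^d$, so the whole simulation takes time polynomial in it. This contradicts Fact 5. ∎

## 5. The algorithm

All probabilities in this section are uniform. Set
$$d=\lceil\log(32s/\varepsilon)\rceil,\qquad\xi=s2^{-d},\qquad r=\left\lceil\sqrt{\log(2/\varepsilon)}\right\rceil,\qquad\delta=2^{-r}/d.$$
Then $\varepsilon/64<\xi\le\varepsilon/32$. For a Boolean function $g$, define
$$v(g)=\min\{\Pr[g=0],\Pr[g=1]\},\qquad I_i(g)=\Pr[g(x)\ne g(x^{\oplus i})],$$
where $x^{\oplus i}$ is $x$ with bit $i$ flipped. Call $i$ *heavy for $g$* if $I_i(g)\ge\delta\,(v(g)+\xi)$. This threshold shrinks as $g$ approaches a constant, which is what allows iteration.

Write $g_\rho$ for the restriction of $g$ by a partial assignment $\rho$. The *cost* of an unlabeled tree for $g$ is the expectation of $v(g_\rho)$, where $\rho$ is the path taken by a uniform input. This equals the tree's error under the best labeling of its leaves.

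The next lemma is a form of a known bound on total influence; compare [BLT].

**Lemma 10.** If $g$ has a tree of size at most $s$, then $\sum_iI_i(g)\le2d\,(v(g)+\xi)$.

*Proof.* Every edge of the cube on which $g$ changes has exactly one endpoint with the minority value. The number of such edges at an input is at most the depth of its leaf. Hence
$$\sum_iI_i(g)\le2\sum_{\text{minority leaves }\rho}|\rho|\,2^{-|\rho|}.$$
Leaves of depth at most $d$ contribute at most $2d\,v(g)$. The others contribute at most $2s\cdot d2^{-d}=2d\xi$. ∎

**Lemma 11 (multiplicative pruning).** Suppose $g$ has a tree of size at most $s$. Then there is a tree of depth at most $d$ and cost at most $2^{-r}v(g)+\frac54\xi$ in which the node at each path $\rho$ queries a variable heavy for $g_\rho$.

*Proof.* Let $T$ be a tree of size at most $s$ for $g$, and let $x,y$ be independent uniform inputs. Walk down $T$ for at most $d$ steps, maintaining a restriction $\rho$ that is initially empty. At a node with variable $i$:

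- If $i$ is heavy for $g_\rho$, follow $x_i$ and add its value to $\rho$.
- Otherwise *skip* $i$: follow $y_i$ and leave $\rho$ unchanged.

Output the label of the leaf reached, or 0 if no leaf is reached. Each step follows a fresh uniform bit, so the walk fails to reach a leaf with probability at most $s2^{-d}=\xi$.

For $0\le j\le d$, let $u^j$ be $x$ with the coordinates skipped after step $j$ replaced by their $y$-values. Then $u^d=x$. If the walk reaches a leaf, its output is $g(u^0)$.

The strings $u^{j-1}$ and $u^j$ can differ only if step $j$ skips a variable. Condition on the first $j-1$ steps, let $\rho$ be the current restriction, and suppose step $j$ skips $i$.

Under this conditioning, $u^{j-1}$ is uniform on the subcube $\rho$. Indeed, the coordinates skipped earlier carry their unread $x$-values. Every other free coordinate is taken from $x$ or from $y$ by a choice made before either of its two bits is seen. Moreover, $x_i$ is independent of $u^{j-1}$, and $u^j$ is obtained from $u^{j-1}$ by replacing coordinate $i$ with $x_i$. So the conditional probability that $g(u^{j-1})\ne g(u^j)$ is
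$$\tfrac12I_i(g_\rho)\le\tfrac\delta2\,(v(g_\rho)+\xi).$$

Conditioned on the first $j-1$ steps, $x$ is also uniform on $\rho$. The mean of $g_\rho$ therefore has expectation equal to the mean of $g$. By concavity of $\min(p,1-p)$, we get $\mathbb E\,v(g_\rho)\le v(g)$.

Summing over the steps, the output differs from $g(x)$ with probability at most
$$\xi+\tfrac{d\delta}2\,(v(g)+\xi)\le2^{-r}v(g)+\tfrac54\xi.$$
Fix a $y$ that achieves this bound. The walk is then a tree in $x$ of the required form. ∎

**Proof of Theorem 3.** Every restriction of the target $f$ has a tree of size at most $s$.

*Estimates.* When the algorithm first meets a restriction $\rho$, it uses random membership queries to estimate the mean of $f_\rho$ and every $I_i(f_\rho)$ to within $\delta\xi/8$. The estimate of the mean gives an estimate $\hat v$ of $v(f_\rho)$ with the same accuracy. The algorithm *lists* the free variables with $\hat I_i\ge\delta(\hat v+\xi)/2$.

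Assume for now that all estimates are accurate. Then every heavy variable is listed. Every listed variable has $I_i(f_\rho)\ge\delta(v(f_\rho)+\xi)/4$. By Lemma 10, each list has at most $8d/\delta$ entries. The algorithm aborts if it meets a longer list.

*One round.* Starting from $\rho$, find a tree of least estimated cost among the trees of depth at most $d$ in which every node queries a variable from its own list. This is done by recursion: compare a single leaf with each listed root, whose two subtrees are optimized separately. The search examines at most $(17d/\delta)^d$ restrictions. By Lemma 11, the tree found has true cost at most $2^{-r}v(f_\rho)+2\xi$.

*Iteration.* Begin with a single leaf. In each of $r$ rounds, replace every leaf $\rho$ by the tree just described for $f_\rho$. If $e_j$ is the cost after $j$ rounds, then $e_{j+1}\le2^{-r}e_j+2\xi$. Hence
$$e_r\le2^{-r^2}+4\xi\le5\varepsilon/8.$$
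Label each leaf by its estimated majority value. This adds at most $\xi$ to the error, so the final error is less than $\varepsilon$.

*Running time.* The number of restrictions examined is at most
$$Q=r\,2^{dr}\,(17d^22^r)^d=2^{O(d(r+\log d))}.$$
By Hoeffding's inequality and a union bound, $O((\delta\xi)^{-2}\log(NQ))$ fresh samples per estimate make all estimates accurate with probability at least $2/3$. The total time is $\mathrm{poly}(N)\cdot2^{O(d(r+\log d))}$. Since $\log d=O(\log\log s+r)$, this is the claimed bound. ∎

## 6. What remains open

The upper and lower bounds differ by $\mathrm{poly}(\log\log s)$ factors in the exponent. This gap matters most for constant $\varepsilon$ under the uniform distribution. There, our results do not decide whether the $s^{O(\log\log s)}$ running time of [BLQT1] can be made polynomial.

## References

- [ABB+] A. Ambainis, K. Balodis, A. Belovs, T. Lee, M. Santha, J. Smotrovs. Separations in query complexity based on pointer functions. *JACM*, 2017.
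- [BLQT1] G. Blanc, J. Lange, M. Qiao, L.-Y. Tan. Properly learning decision trees in almost polynomial time. FOCS 2021. arXiv:2109.00637.
- [BLQT2] G. Blanc, J. Lange, M. Qiao, L.-Y. Tan. Open problem: Properly learning decision trees in polynomial time? COLT 2022. arXiv:2206.14431.
- [BLT] G. Blanc, J. Lange, L.-Y. Tan. Top-down induction of decision trees: rigorous guarantees and inherent limitations. ITCS 2020.
- [BS] E. Ben-Sasson, M. Sudan. Short PCPs with polylog query complexity. *SIAM J. Comput.*, 2008.
- [Bsh] N. Bshouty. Exact learning Boolean functions via the monotone theory. *Inf. Comput.*, 1995.
- [CRGS] B. Cavalar, S. F. de Rezende, M. Gray, R. Santhanam. ETH-hardness of learning monotone circuits and approximating their size. arXiv:2607.12331.
- [Din] I. Dinur. The PCP theorem by gap amplification. *JACM*, 2007.
- [dR] S. F. de Rezende. Automating tree-like resolution in time $n^{o(\log n)}$ is ETH-hard. ECCC TR21-033.
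- [EH] A. Ehrenfeucht, D. Haussler. Learning decision trees from random examples. *Inf. Comput.*, 1989.
- [GPW] M. Göös, T. Pitassi, T. Watson. Deterministic communication vs. partition number. FOCS 2015.
- [IPZ] R. Impagliazzo, R. Paturi, F. Zane. Which problems have strongly exponential complexity? *JCSS*, 2001.
- [Kil] J. Kilian. A note on efficient zero-knowledge proofs and arguments. STOC 1992.
- [KST1] C. Koch, C. Strassle, L.-Y. Tan. Superpolynomial lower bounds for decision tree learning and testing. SODA 2023. arXiv:2210.06375.
- [KST2] C. Koch, C. Strassle, L.-Y. Tan. Properly learning decision trees with queries is NP-hard. FOCS 2023. arXiv:2307.04093.
- [KST3] C. Koch, C. Strassle, L.-Y. Tan. Superconstant inapproximability of decision tree learning. COLT 2024. arXiv:2407.01402.
- [Mer] R. Merkle. A certified digital signature. CRYPTO 1989.
- [Mic] S. Micali. Computationally sound proofs. *SIAM J. Comput.*, 2000.
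- [OSSS] R. O'Donnell, M. Saks, O. Schramm, R. Servedio. Every decision tree has an influential variable. FOCS 2005.
- [PY] C. Papadimitriou, M. Yannakakis. Optimization, approximation, and complexity classes. *JCSS*, 1991.
- [Sie] D. Sieling. Minimization of decision trees is hard to approximate. *JCSS*, 2008.
- [Var] G. Vardi. Hardness of learning juntas and decision trees from subexponential LWE. arXiv:2611.41514.
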